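\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{Uniqueness for the wave equation\\ with Sobolev coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite energy solutions of $\partial_t^2u=\nabla\cdot(A\nabla u)$, where the uniformly elliptic matrix $A$ depends on time and space. The classical uniqueness theorems require pointwise control of the oscillations of $A$, such as a Lipschitz or log-Lipschitz bound. We determine what happens when the derivatives of $A$ are only in $L^p$. In one space dimension, uniqueness holds if they are in $L^2$ and fails if they are only in weak $L^2$. The proof rests on a logarithmic estimate for the quadratic variation of the solution along characteristics. In higher dimension, uniqueness fails for coefficients that belong to $W^{1,p}$ for every finite $p$, and we find the optimal growth of the $L^p$ norms of $\partial_tA$ under which it holds.
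\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eqn:wave}
\begin{cases}
\partial_t^2u(t,x)-\nabla\cdot\big(A(t,x)\nabla u(t,x)\big)=0\\
u(0,x)=u_0(x),\quad \partial_tu(0,x)=u_1(x),
\end{cases}
\end{equation}
where $(t,x)\in(0,T)\times\R^d$ and $A$ is a bounded, symmetric, uniformly elliptic matrix. It describes waves in a medium whose properties change in time. For smooth solutions one has the identity
\begin{equation}\label{eqn:energy}
\frac{d}{dt}\int_{\R^d}\big(|\partial_tu|^2+A\nabla u\cdot\nabla u\big)\,dx=\int_{\R^d}\partial_tA\,\nabla u\cdot\nabla u\,dx .
\end{equation}
If $\partial_tA$ is bounded, the Gronwall lemma applies, and \eqref{eqn:wave} has a unique finite energy solution with no regularity of $A$ in $x$; see \cite{LM}, and \cite{HS} for an early study of discontinuous coefficients.

The theory of rougher coefficients began with Colombini, De Giorgi and Spagnolo \cite{CDS}, who treated matrices depending only on time. Colombini and Lerner \cite{CL} proved well-posedness, with a loss of derivatives, when $A$ is log-Lipschitz in all variables. Colombini and M\'etivier \cite{CM} obtained local uniqueness in that class, and Zygmund coefficients are treated in \cite{CDFM} (see \cite{CR,GG} for recent developments). In the opposite direction, Colombini, Jannelli and Spagnolo \cite{CJS} found a nonzero solution with zero data for an equation $\partial_t^2u-a(t)\partial_x^2u+q(t,x)u=0$, where $a$ is H\"older continuous with every exponent less than one; see also \cite{CD}. In these examples the lower order term is essential, and $a$ cannot have an integrable derivative.

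For first order equations, pointwise bounds of this kind can be replaced by integral ones. DiPerna and Lions \cite{DL} and Ambrosio \cite{A} proved uniqueness for transport equations with Sobolev or $BV$ velocity, and Colombo, Crippa and Spirito \cite{CCS} allowed a zero order coefficient that is only integrable. In \eqref{eqn:energy} the matrix $\partial_tA$ acts as such a coefficient, but the energy is not transported by a vector field and there is no renormalization. This leaves the question: \emph{are finite energy solutions of \eqref{eqn:wave} unique when the first derivatives of $A$ are in $L^p$?} As far as we know, it has not been answered for any $2\le p<\infty$ in any dimension. We answer it for all $p$ and $d$:
\begin{center}
uniqueness holds if and only if $p=\infty$, or $d=1$ and $p\ge2$.
\end{center}
For $d=1$ it already fails in weak $L^2$. For $d\ge2$ we locate the threshold between finite $p$ and $p=\infty$.

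Let us describe formally the argument for $d=1$, where $A=c^2$. A coefficient in $H^1$ may be discontinuous, and its characteristics may merge and split. Let $v$ satisfy $\partial_xv=\partial_tu$ and $\partial_tv=c^2\partial_xu$, and set
$$r=c^{1/2}u+c^{-1/2}v,\qquad s=c^{1/2}u-c^{-1/2}v,\qquad b=\tfrac12\log c .$$
Then
\begin{equation}\label{eqn:formal}
dr=s\,db\quad\mbox{along }\dot x=-c,\qquad ds=r\,db\quad\mbox{along }\dot x=c .
\end{equation}
We measure the solution by its quadratic variation. This quantity is invariant under reparametrization, so it is not affected by the compression of characteristics. It just fails to control the integrals in \eqref{eqn:formal}, because $b$ is only in $H^{1/2}$ along a curve. If we cut $b$ at frequency $2^n$, we lose a factor $\sqrt n$ and make an error of order $2^{-\sigma n}$. Denoting by $N$ the quadratic variation in a time slab and by $N_0$ its initial value, we arrive at
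\begin{equation}\label{eqn:strategy}
N\le CN_0+C\sqrt n\,\|Dc\|_{L^2({\rm slab})}\,N+C2^{-\sigma n}.
\end{equation}
We use about $n\|Dc\|_{L^2}^2$ slabs, so that in each of them the middle term can be absorbed. For zero data this gives
$$N\le C\exp\big(Cn\|Dc\|_{L^2}^2\big)\,2^{-\sigma n},$$
and $N=0$ follows for short times by letting $n\to\infty$. This last step, in which a short time interval makes the Gronwall factor weaker than an exponentially small error, is the one used in \cite[Section 5]{CCS} for vector fields with divergence in $BMO$; arguments of this type go back to Yudovich (see \cite{Y}). Characteristics with non-Lipschitz speed were used by Bressan, Chen and Zhang \cite{BCZ} to prove uniqueness for the nonlinear variational wave equation. They rely on conservation of energy, which is not available here.

\smallskip
Section~\ref{sec:main} contains the definitions and the statements. We prove uniqueness for $d=1$ in Section~\ref{sec:1d} and for $d\ge2$ in Section~\ref{sec:nd}. The counterexamples are built in Section~\ref{sec:non}.

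\section{Preliminaries and statement of the main results}\label{sec:main}

We write $\nabla$ for the gradient in $x$ and $D=(\partial_t,\nabla)$. The matrix $A$ is always measurable and symmetric, and for some $\Lambda\ge1$
\begin{equation}\label{eqn:ell}
\Lambda^{-2}|\xi|^2\le A(t,x)\xi\cdot\xi\le\Lambda^2|\xi|^2\qquad\forall\xi\in\R^d .
\end{equation}
When $d=1$ we write $a$ in place of $A$.

\begin{definition}
A distributional solution $u$ of the equation in \eqref{eqn:wave} has finite energy if $u$ and $Du$ belong to $L^\infty((0,T);L^2(\R^d))$. It has locally finite energy if the same holds with $\R^d$ replaced by any ball.
\end{definition}

By the equation, $\partial_tu$ is then Lipschitz in time with values in $H^{-1}$ (locally, in the second case), so the initial conditions are meaningful. By linearity, uniqueness means that $u=0$ whenever $u_0=u_1=0$.

\begin{theorem}\label{thm:1d}
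Let $d=1$.
\begin{itemize}
\item[(i)] Assume that $Da\in L^2((0,T)\times(-X,X))$ for every $X>0$. Then \eqref{eqn:wave} has at most one solution with locally finite energy.
\item[(ii)] For every $\eps>0$ and every integer $l\ge2$ there is a function $a$ on $\R^2$, smooth outside the origin and equal to $1$ outside a compact set, with
$$|a-1|\le\eps,\qquad |Da(t,x)|\le\frac{C}{|t|+|x|},$$
and there is a solution $u\in C^l(\R^2)$ of $\partial_t^2u=\partial_x(a\partial_xu)$ such that $0\in\supp u\subseteq\{|x|\le t\}$. In particular $Da\in L^{2,\infty}$, and $Da\in L^p$ for every $p<2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:nd}
Let $d\ge2$ and let $\theta:[1,\infty)\to(0,\infty)$ be nondecreasing.
\begin{itemize}
\item[(i)] Assume that $\int_1^\infty dp/\theta(p)=\infty$ and that
$$\|\partial_tA\|_{L^p((0,T)\times\R^d)}\le\theta(p)\qquad\mbox{for all large }p .$$
Then \eqref{eqn:wave} has at most one finite energy solution.
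\item[(ii)] Assume that $\int_1^\infty dp/\theta(p)<\infty$. Then there is a function $a$ on $\R^{1+d}$, smooth for $t\ne0$ and equal to $1$ outside a compact set, with
$$|a-1|\le\tfrac12,\qquad\|Da\|_{L^p(\R^{1+d})}\le\theta(p)\qquad\forall p\in[1,\infty),$$
and there is a solution $u\in C^\infty(\R^{1+d})$ of
\begin{equation}\label{eqn:diag}
\partial_t^2u=\partial_{1}(a\,\partial_{1}u)+\partial_{2}^2u+\dots+\partial_{d}^2u
\end{equation}
such that $0\in\supp u\subseteq\{t\ge0,\ |x|\le t+1\}$.
\end{itemize}
\end{theorem}

Choosing $\theta(p)=p^2$ in Theorem~\ref{thm:nd}(ii), and recalling the classical case $p=\infty$, we obtain the answer stated in the introduction.

\begin{corollary}
Let $1\le p\le\infty$. Finite energy solutions of \eqref{eqn:wave} are unique for every $A$ satisfying \eqref{eqn:ell} and $DA\in L^p((0,T)\times\R^d)$ if and only if either $p=\infty$, or $d=1$ and $p\ge2$.
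\end{corollary}

\begin{remark}
Theorem~\ref{thm:nd}(i) needs no regularity in $x$. With $\theta(p)=Cp$ it covers compactly supported, exponentially integrable $\partial_tA$. The growth $\theta(p)=p(1+\log p)^\alpha$ guarantees uniqueness exactly when $\alpha\le1$. By reflection, Theorem~\ref{thm:1d}(i) also applies to the Dirichlet problem on an interval. We make no claim on the existence of finite energy solutions for arbitrary data.
\end{remark}

The quadratic variation of a function $f$ on an interval $I$ is
$$V(f;I)=\sup\Big\{\Big(\sum_i|f(t_{i+1})-f(t_i)|^2\Big)^{1/2}:\ t_0<t_1<\dots<t_m\mbox{ in }I\Big\}.$$
It is a seminorm. If $I$ is split into consecutive closed intervals $I_i$, then
\begin{equation}\label{eqn:V}
\sum_iV(f;I_i)^2\le V(f;I)^2\le C\sum_i\Big(V(f;I_i)+\sup_{I_i}|f|\Big)^2 .
\end{equation}
For the second inequality, bound each increment that is not contained in a single $I_i$ by the sum of two suprema; each supremum is used at most twice.

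We denote by $[f]_{H^\alpha(I)}$ the Gagliardo seminorm. Its square is superadditive in $I$, and for $0<\kappa<1/2$ we have the Morrey inequality
\begin{equation}\label{eqn:morrey}
|f(t'')-f(t')|\le C|t''-t'|^{\kappa}\,[f]_{H^{1/2+\kappa}(t',t'')} .
\end{equation}

\section{Uniqueness in one space dimension}\label{sec:1d}

In this section constants depend only on $\Lambda$ unless stated otherwise. We begin with a borderline form of Young's inequality \cite{Yo}, with a logarithmic loss as in \cite{BG}.

\begin{lemma}\label{lemma:young}
Let $J$ be a compact interval, let $g$ be Lipschitz on $J$ and let $n\ge1$ be an integer. Set
$$G=\sqrt n\,[g]_{H^{1/2}(J)}+2^{-2n}|J|\Lip(g).$$
Then $V(g;J)\le CG$, and for every bounded measurable $f$ and every interval $J'\subseteq J$
\begin{equation}\label{eqn:young}
\Big|\int_{J'}f\,dg\Big|\le CG\Big(V(f;J')+\sup_{J'}|f|\Big).
\end{equation}
\end{lemma}
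\begin{proof}
By scaling, and extending $f$ by zero outside $J'$, we may take $J'=J=[0,1]$. For $j\ge0$ let $g_j$ be the part of the cosine series of $g$ with indices in $[2^j,2^{j+1})$, and let $\alpha_j=2^{j/2}\|g_j\|_{L^2}$. Then $\sum_j\alpha_j^2\le C[g]_{H^{1/2}}^2$ and $\alpha_j\le C2^{-j/2}\Lip(g)$. Splitting the sum at $j=4n$ gives $\sum_j\alpha_j\le CG$. It is therefore enough to prove both inequalities for $g_j$, with $\alpha_j$ in place of $G$.

Divide $[0,1]$ into the intervals $I_i=[t_i,t_{i+1}]$ of length $2^{-j}$, and let $\omega_i=\sup_{I_i}|g_j|+\int_{I_i}|g_j'|$. We have
$$\sum_i\omega_i^2\le C\big(2^j\|g_j\|_{L^2}^2+2^{-j}\|g_j'\|_{L^2}^2\big)\le C\alpha_j^2,$$
so that $V(g_j;J)\le C\alpha_j$ by \eqref{eqn:V}. Moreover
$$\int_0^1f\,dg_j=\sum_i\int_{I_i}(f-f(t_i))\,dg_j+\sum_if(t_i)\big(g_j(t_{i+1})-g_j(t_i)\big).$$
After a summation by parts in the last sum, the right-hand side is bounded by $C\sum_iV(f;I_i)\omega_i+C\sup|f|\max_i\omega_i$. We conclude by the Cauchy--Schwarz inequality and \eqref{eqn:V}.
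\end{proof}

The main estimate is local. We fix the following setting until the end of the proof of Proposition~\ref{prop:local}. Let
$$L=4\Lambda,\qquad Q=(0,1)\times(-L,L),\qquad\cT=\{0\le t\le1,\ |x|\le1+\Lambda-\Lambda t\}.$$
Let $c\in H^1(Q)$ satisfy $\Lambda^{-1}\le c\le\Lambda$ and $\|Dc\|_{L^2(Q)}\le1$. Let $U=(u,v)\in H^1(Q;\R^2)$ satisfy
\begin{equation}\label{eqn:system}
\partial_tu=\partial_xv,\qquad\partial_tv=c^2\partial_xu,\qquad E:=\operatorname*{ess\,sup}_{0<t<1}\|DU(t,\cdot)\|_{L^2(-L,L)}<\infty .
\end{equation}
Then $U$ has a representative such that
\begin{equation}\label{eqn:holder}
|U(P)-U(P')|\le CE|P-P'|^{1/2}\qquad\forall P,P'\in\overline Q .
\end{equation}
In $x$ this is the Sobolev embedding; in $t$ it follows by comparing $U$ with its averages on intervals of length $|t-t'|$. By reflecting $c$ and interpolating with its mean through a cutoff, we extend it to $\R^2$ with the same bounds and with $\|Dc\|_{L^2(\R^2)}\le C\|Dc\|_{L^2(Q)}$.

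For a.e.\ $t$ the function $c(t,\cdot)$ is continuous. A \emph{left} (respectively \emph{right}) \emph{characteristic} is a Lipschitz function $\gamma$ such that $\gamma'=-c(t,\gamma)$ (respectively $\gamma'=c(t,\gamma)$) a.e. We identify $\gamma$ with its graph and write $f_\gamma(t)=f(t,\gamma(t))$. By Carath\'eodory's theorem, characteristics of both kinds pass through every point, and every characteristic can be continued to all of $\R$. They need not be unique, but the maximum of two left characteristics is a left characteristic. A characteristic through a point of $\cT$ stays in $\cT$ at all earlier times $t\ge0$, and it stays in $\{|x|\le3\Lambda\}$ for $0\le t\le1$. The symmetry $(x,v)\mapsto(-x,-v)$ exchanges the two families.

The trace theorem gives only $U_\gamma\in H^{1/2}$. We first show that the equation improves this.

\begin{lemma}\label{lemma:trace}
Let $\kappa=1/16$. For every characteristic $\gamma$ that meets $\cT$ we have $[U_\gamma]_{H^{1/2+\kappa}(0,1)}\le CE$.
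\end{lemma}
\begin{proof}
Since $1/2+\kappa<4/7$, in view of \eqref{eqn:holder} it is enough to show that for small $\ell>0$
\begin{equation}\label{eqn:besov}
\int_0^{1-\ell}|U_\gamma(t+\ell)-U_\gamma(t)|^2\,dt\le C\ell^{8/7}E^2 .
\end{equation}
Let $\gamma$ be a left characteristic, and put $m=\ell^{-1/7}$, $w=m\ell$, $\eps=\ell/m$. Cover $[0,1]$ by intervals $J\subseteq[0,1]$ of length $2w$, with bounded overlap, so that each $[t,t+\ell]$ lies in one of them. Let $Q_J\subseteq Q$ be the rectangle with time side $J$ and width $20\Lambda w$ centred at a point of $\gamma$. Denote by $c_J$ the mean of $c$ on $Q_J$, and set $\beta_J=\|Dc\|_{L^2(Q_J)}$ and $e_J=\|DU\|_{L^2(Q_J)}$. The Poincar\'e and trace inequalities give
$$\|c-c_J\|_{L^2(Q_J)}+\int_J|c_\gamma-c_J|\,dt\le Cw\beta_J .$$
The functions $R=v+c_Ju$ and $S=v-c_Ju$ satisfy
$$(\partial_t-c_J\partial_x)R=(\partial_t+c_J\partial_x)S=F:=(c^2-c_J^2)\partial_xu,\qquad\|F\|_{L^1(Q_J)}\le Cw^{3/2}\beta_JE .$$
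Let a bar denote the average in space over $[x,x+\eps]$. Then $|\bar U-U|\le C\eps^{1/2}E$ and $|\partial_x\bar R|\le C\eps^{-1/2}E$. The integral of $|\bar F|$ over $J$, along any $\Lambda$-Lipschitz graph that meets $\gamma$ over $J$, is at most $\eps^{-1}\|F\|_{L^1(Q_J)}\le C\delta_J$, where $\delta_J=m^2w^{1/2}\beta_JE$.

Since $(\bar R_\gamma)'=\bar F_\gamma+(c_J-c_\gamma)(\partial_x\bar R)_\gamma$, the oscillation of $\bar R_\gamma$ on $J$ is at most $C\delta_J$. To treat $S$, choose $\tau\in J$ such that the squared $L^2$ norm of $\partial_xS(\tau,\cdot)$ on the section of $Q_J$ is at most $Ce_J^2/w$. Integrating along lines of slope $c_J$, we get
$$|\bar S_\gamma(t)-f(t)|\le C\delta_J,\qquad f(t):=\bar S\big(\tau,\gamma(t)+c_J(\tau-t)\big).$$
The derivative of $\gamma(t)-c_Jt$ lies in $[-2\Lambda,-2/\Lambda]$, so $\|f'\|_{L^2(J)}^2\le Ce_J^2/w$. As $U$ is a bounded linear function of $(R,S)$, we conclude that
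$$\int_{\{t:\,[t,t+\ell]\subseteq J\}}|U_\gamma(t+\ell)-U_\gamma(t)|^2\,dt\le C\Big(\frac{\ell^2}{w}e_J^2+w\delta_J^2+w\eps E^2\Big).$$
There are at most $C/w$ intervals, and $\sum_Je_J^2\le CE^2$, $\sum_J\beta_J^2\le C$. Summing over $J$, we obtain the bound $C(\ell/m+m^6\ell^2)E^2$, which is \eqref{eqn:besov}.
\end{proof}

We can now give a rigorous version of \eqref{eqn:formal}. For $0<h<1$ let $k$ be a standard mollification of $c$ at scale $h$, and define
\begin{equation}\label{eqn:rs}
b=\tfrac12\log k,\qquad r=k^{1/2}u+k^{-1/2}v,\qquad s=k^{1/2}u-k^{-1/2}v .
\end{equation}
Note that $|Db|\le C/h$ and $\|Db\|_{L^2(\R^2)}\le C\|Dc\|_{L^2(Q)}$. The averaging over thin strips in the next proof is a device of Dafermos \cite{D}.

\begin{lemma}\label{lemma:char}
Let $\gamma$ be a left characteristic that meets $\cT$, and let $0\le t'<t''\le1$. Then
\begin{equation}\label{eqn:char}
\Big|r_\gamma(t'')-r_\gamma(t')-\int_{t'}^{t''}s_\gamma\,db_\gamma\Big|\le Ch^\kappa E .
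\end{equation}
The same holds for right characteristics, with $r$ and $s$ exchanged.
\end{lemma}
\begin{proof}
Let $U^\eps(t)=(u^\eps,v^\eps)(t)$ be the average of $U(t,\gamma(t)+y)$ over $0<y<\eps$. The function $U(t,\gamma(t)+y)$ is in $H^1((0,1)^2)$ and is continuous, so $U^\eps\to U_\gamma$ uniformly and in $H^{1/2}(0,1)$. By \eqref{eqn:system},
$$(v^\eps)'+c_\gamma(u^\eps)'=\frac1\eps\int_{\gamma(t)}^{\gamma(t)+\eps}(c^2-c_\gamma^2)\,\partial_xu\,dx .$$
The right-hand side is bounded by $CE\|\partial_xc(t,\cdot)\|_{L^2(\gamma(t),\gamma(t)+\eps)}$, and hence tends to $0$ in $L^1(0,1)$. Define $r^\eps,s^\eps$ by \eqref{eqn:rs}, using $k_\gamma$ and $U^\eps$. Then
$$(r^\eps)'-s^\eps b_\gamma'=k_\gamma^{-1/2}\big((v^\eps)'+c_\gamma(u^\eps)'\big)+\varphi\,(u^\eps)',\qquad\varphi:=k_\gamma^{-1/2}(k_\gamma-c_\gamma).$$
The trace theorem gives $\|\varphi\|_{H^{1/2}(0,1)}\le C$. From $\|k-c\|_{L^2}\le Ch$ and $\sup_x|f|^2\le2\|f\|_{L^2(\R)}\|\partial_xf\|_{L^2(\R)}$ we get $\|\varphi\|_{L^2(0,1)}\le Ch^{1/2}$. By interpolation, $\|\varphi\|_{H^{1/2-\kappa}(0,1)}\le Ch^\kappa$.

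Let $\chi\in C_c^\infty(0,1)$ be an average of indicator functions of intervals. Such indicators are uniformly bounded multipliers on $H^{1/2-\kappa}$. We multiply by $\chi$, integrate, and let $\eps\to0$, using the duality between $H^{-1/2}$ and $H^{1/2}$. With Lemma~\ref{lemma:trace} this yields
$$\Big|\int_0^1(\chi'r_\gamma+\chi s_\gamma b_\gamma')\,dt\Big|=|\langle u_\gamma',\chi\varphi\rangle|\le C[u_\gamma]_{H^{1/2+\kappa}}\|\chi\varphi\|_{H^{1/2-\kappa}}\le Ch^\kappa E .$$
It remains to let $\chi$ tend to the indicator function of $(t',t'')$.
\end{proof}

The following proposition is the precise form of \eqref{eqn:strategy}.

\begin{proposition}\label{prop:local}
There are $\eta,\sigma,n_0,C>0$, depending only on $\Lambda$, with the following property. If $n\ge n_0$ is an integer and $\sqrt n\,\|Dc\|_{L^2(Q)}\le\eta$, then
$$V(U(1,\cdot);[-1,1])+\sup_{|x|\le1}|U(1,x)-U(0,x)|\le C\,V(U(0,\cdot);[-L,L])+C2^{-\sigma n}E .$$
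\end{proposition}
\begin{proof}
We take $h=2^{-n}$ in \eqref{eqn:rs}. Subtracting a constant from $U$, we may assume that $U(0,0)=0$. Let $N_0=V(U(0,\cdot);[-L,L])$ and
$$N=N_0+\sup\big\{V(U_\gamma;I):\ \gamma\mbox{ is a characteristic whose graph over }I\mbox{ lies in }\cT\big\}.$$
This is finite by \eqref{eqn:holder}. Following characteristics backwards, we see that $|U|\le N$ on $\cT$. All the sets used below lie in a square $\mathcal Q$ whose size depends only on $\Lambda$. We introduce the measure
$$\mu(Z)=\int_{Z\cap\mathcal Q}\big(n|Db|^2+h^2\big)\,dx\,dt .$$
Its total mass is at most $C(\eta^2+h^2)$, which we may assume to be less than $1$.

{\it Step 1: blocks.} We call \emph{block} a set $Z=\{t\in J,\ \gamma_-(t)\le x\le\gamma_+(t)\}$, where $J$ is a compact interval, the sides $\gamma_\pm$ are $\Lambda$-Lipschitz, and
\begin{equation}\label{eqn:block}
2\Lambda^{-1}|J|\le\gamma_+-\gamma_-\le2\Lambda|J|\qquad\mbox{on }J .
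\end{equation}
The map $(t,y)\mapsto(t,\gamma_-+y(\gamma_+-\gamma_-)/|J|)$ is uniformly bi-Lipschitz from $J\times[0,|J|]$ onto $Z$. Hence, if $\gamma$ is a $\Lambda$-Lipschitz graph over $J$ contained in $Z$, the trace theorem gives $[b_\gamma]_{H^{1/2}(J)}\le C\|Db\|_{L^2(Z)}$. Also $|J|\Lip(b_\gamma)\le C|Z|^{1/2}/h$. By Lemma~\ref{lemma:young}, for every interval $J'\subseteq J$,
\begin{equation}\label{eqn:blockest}
V(b_\gamma;J)\le C\mu(Z)^{1/2},\qquad\Big|\int_{J'}f\,db_\gamma\Big|\le C\mu(Z)^{1/2}\Big(V(f;J')+\sup_{J'}|f|\Big).
\end{equation}
Applying the first inequality to the block with sides $\gamma$ and $\gamma+2$ over $[0,1]$, we deduce from \eqref{eqn:rs} that
\begin{equation}\label{eqn:rsN}
\sup_\cT(|r|+|s|)\le CN,\qquad V(r_\gamma;I)+V(s_\gamma;I)\le CN
\end{equation}
for all characteristic arcs in $\cT$. If $\Delta$ denotes the increment between two points of $\cT$, \eqref{eqn:rs} also gives
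\begin{equation}\label{eqn:incr}
|\Delta U|\le C(|\Delta r|+|\Delta s|+N|\Delta b|),\qquad|\Delta r|\le C(|\Delta U|+N|\Delta b|).
\end{equation}

Blocks arise as follows. Let $\gamma_\pm$ be left characteristics, and let $\Gamma$ be a right characteristic with $\Gamma(t')=\gamma_-(t')$ and $\Gamma(t'')=\gamma_+(t'')$, where $t'<t''$. Then
$$\gamma_+(t)-\gamma_-(t)=\int_{t'}^t(\Gamma'-\gamma_-')+\int_t^{t''}(\Gamma'-\gamma_+')\qquad\forall t\in[t',t''],$$
and both integrands lie in $[2/\Lambda,2\Lambda]$. So the region between $\gamma_-$ and $\gamma_+$ over $[t',t'']$ is a block. We call $\Gamma$ its \emph{diagonal}.

{\it Step 2: the estimate in a strip.} Let $\gamma_-\le\gamma_+$ be left characteristics defined on $\R$, let $\Sigma$ be the strip between them, and let $B=\mu(\Sigma)^{1/2}\le1$. We write $f_\pm$ for $f_{\gamma_\pm}$. Suppose that at some time $t_*$ both curves are in $\cT$ and $\gamma_+(t_*)-\gamma_-(t_*)>h^\kappa$. We claim that
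\begin{equation}\label{eqn:strip}
|(r_+-r_-)(t_*)|+N|(b_+-b_-)(t_*)|\le C\big(|U_+(0)-U_-(0)|+NB+h^{\kappa/2}E\big).
\end{equation}

Let $t_0\in[0,t_*]$ be the smallest time such that $\gamma_+-\gamma_-\ge h^\kappa$ on $[t_0,t_*]$. Either $t_0=0$, or the width at time $t_0$ equals $h^\kappa$. In both cases, by \eqref{eqn:holder},
\begin{equation}\label{eqn:bottom}
|U_+(t_0)-U_-(t_0)|\le|U_+(0)-U_-(0)|+Ch^{\kappa/2}E .
\end{equation}
Given $t_m\le t_*$, follow a right characteristic from $(t_m,\gamma_-(t_m))$ until it meets $\gamma_+$, and call $t_{m+1}$ the meeting time. This produces blocks $Z_0,\dots,Z_M\subseteq\Sigma$ over the intervals $J_m=[t_m,t_{m+1}]$, with $t_M\le t_*<t_{M+1}$. By \eqref{eqn:block}, $M\le Ch^{-\kappa}$. Set $\beta_m=\mu(Z_m)^{1/2}$, so that $\sum_m\beta_m^2\le B^2$. Applying \eqref{eqn:blockest} to the two sides and to the diagonal, we get
\begin{equation}\label{eqn:bdiff}
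V(b_\pm;J_m)+\sup_{J_m}|b_+-b_-|\le C\beta_m\qquad(0\le m\le M).
\end{equation}
This bounds the second term in \eqref{eqn:strip}. Together with \eqref{eqn:incr} and \eqref{eqn:bottom}, it also bounds $|(r_+-r_-)(t_0)|$ by the right-hand side of \eqref{eqn:strip}. By Lemma~\ref{lemma:char}, it remains to estimate
$$\int_{t_0}^{t_*}s_+\,db_+-\int_{t_0}^{t_*}s_-\,db_- .$$

The interval $[t_M,t_*]$ contributes at most $CN\beta_M$, by \eqref{eqn:blockest} and \eqref{eqn:rsN}. For $m<M$ we put $g_m=(b_+-b_-)(t_m)$ and write the contribution of $J_m$ as
\begin{equation}\label{eqn:four}
\begin{split}
&\int_{J_m}\big(s_+-s_+(t_{m+1})\big)\,db_+-\int_{J_m}\big(s_--s_-(t_m)\big)\,db_-\\
&\qquad+\big(s_+(t_{m+1})-s_-(t_m)\big)\big(b_+(t_{m+1})-b_+(t_m)\big)+s_-(t_m)\,(g_{m+1}-g_m).
\end{split}
\end{equation}
By \eqref{eqn:blockest}, the two integrals are bounded by $C\beta_mV(s_\pm;J_m)$. Their sum over $m$ is at most $CNB$, by the Cauchy--Schwarz inequality, \eqref{eqn:V} and \eqref{eqn:rsN}.

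The first factor of the third term is the increment of $s$ along the diagonal of $Z_m$, which is a right characteristic in $\cT$. By Lemma~\ref{lemma:char}, \eqref{eqn:blockest} and \eqref{eqn:rsN}, it is at most $C(N\beta_m+h^\kappa E)$. So the third terms add up to at most
$$C\sum_{m<M}(N\beta_m+h^\kappa E)\beta_m\le CNB^2+Ch^\kappa M^{1/2}EB\le CNB+Ch^{\kappa/2}E .$$

Finally, we sum the last terms in \eqref{eqn:four} by parts. Since $|g_m|\le C\beta_m$ by \eqref{eqn:bdiff}, the result is at most $CB\big(V(s_-;[t_0,t_*])+\sup_\cT|s|\big)\le CNB$. This proves \eqref{eqn:strip}.

{\it Step 3: the bound on $N$.} Consider a right characteristic arc $\Gamma$ in $\cT$ and a partition of its time interval. By \eqref{eqn:morrey} and Lemma~\ref{lemma:trace}, the intervals shorter than $h^{\kappa/2}$ contribute at most $Ch^{\kappa^2}E^2$ to the sum of the squared increments of $U_\Gamma$. There are at most $h^{-\kappa/2}$ other intervals $[t_i',t_i'']$.

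Through the points of $\Gamma$ at the times $t_i',t_i''$ we draw left characteristics, and we replace each of them by its maximum with those drawn through earlier points. The new curves are ordered. They pass through the same points, because left characteristics decrease and $\Gamma$ increases. In this way each interval $[t_i',t_i'']$ determines a strip $\Sigma_i$, with sides $\gamma_-^i\le\gamma_+^i$, and these strips have disjoint interiors. Let $B_i=\mu(\Sigma_i)^{1/2}$, and let $\omega_i$ be the modulus of the increment of $U(0,\cdot)$ between $\gamma_-^i(0)$ and $\gamma_+^i(0)$.

The part of $\Sigma_i$ over $[t_i',t_i'']$ is a block with diagonal $\Gamma$. For $n_0$ large its width exceeds $h^\kappa$, so \eqref{eqn:strip} applies with $t_*=t_i'$. By Lemma~\ref{lemma:char} and \eqref{eqn:blockest}, each of the following increments over $[t_i',t_i'']$ is at most $C(NB_i+h^\kappa E)$: that of $r$ along $\gamma_+^i$, that of $s$ along $\Gamma$, and that of $Nb$ along $\Gamma$. Hence \eqref{eqn:incr} gives
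$$|U_\Gamma(t_i'')-U_\Gamma(t_i')|\le C\big(\omega_i+NB_i+h^{\kappa/2}E\big).$$
We have $\sum_i\omega_i^2\le N_0^2$ and $\sum_iB_i^2\le C(\eta^2+h^2)$. We square, sum over $i$, and argue in the same way for left characteristics. With $\sigma=\kappa^2/2$ we obtain
$$N\le CN_0+C(\eta+h)N+Ch^\sigma E .$$
For $\eta$ small and $n_0$ large it follows that $N\le CN_0+Ch^\sigma E$. This also bounds $\sup_{|x|\le1}|U(1,x)-U(0,x)|\le2N$.

{\it Step 4: the variation at time $1$.} Consider a partition of $[-1,1]$. The intervals shorter than $h^{\kappa/2}$ contribute at most $Ch^{\kappa/2}E^2$ to the sum of the squared increments of $U(1,\cdot)$. Through the endpoints of the other intervals we draw ordered left characteristics, and \eqref{eqn:strip} with $t_*=1$ controls the increments of $r$ and $Nb$. Ordered right characteristics control the increments of $s$ in the same way. Using \eqref{eqn:incr} and summing as in Step 3, we find $V(U(1,\cdot);[-1,1])\le CN+Ch^\sigma E$.
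\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1d}(i)]
Let $u$ be a solution with locally finite energy and zero data. Set $c=\sqrt a$, $v(t,x)=\int_0^ta\,\partial_xu\,dt'$ and $U=(u,v)$. The equation and the condition $u_1=0$ give $\partial_xv=\partial_tu$. So $U$ solves the system in \eqref{eqn:system}, and $U(0,\cdot)=0$. Fix $X\ge(L+1)T$ and let
$$E_X=\operatorname*{ess\,sup}_{0<t<T}\|DU(t,\cdot)\|_{L^2(-X,X)},\qquad I(t)=[-X+Lt,X-Lt],\qquad\omega(t)=V(U(t,\cdot);I(t)).$$

Let $n\ge n_0$, and suppose that
\begin{equation}\label{eqn:slab}
n\int_{t}^{t+\tau}\!\!\int_{-X}^X|Dc|^2\le\eta^2 .
\end{equation}
Divide $I(t+\tau)$ into equal intervals $[x_i,x_{i+1}]$ of length between $\tau/2$ and $\tau$. We apply Proposition~\ref{prop:local} after the change of variables $(t',x')\mapsto(t+\tau t',x_i+\tau x')$. This leaves the $L^2$ norm of $Dc$ unchanged, and it gives $E\le\tau^{1/2}E_X$. For $W=U(t+\tau,\cdot)-U(t,\cdot)$ we get
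$$V(W;[x_i,x_{i+1}])+\sup_{[x_i,x_{i+1}]}|W|\le C\,V\big(U(t,\cdot);[x_i-L\tau,x_i+L\tau]\big)+C2^{-\sigma n}\tau^{1/2}E_X .$$
The intervals on the right lie in $I(t)$ and have bounded overlap, and there are at most $CX/\tau$ of them. By \eqref{eqn:V}, for some $C_0\ge2$ depending only on $\Lambda$,
\begin{equation}\label{eqn:step}
\omega(t+\tau)\le C_0\,\omega(t)+C2^{-\sigma n}X^{1/2}E_X .
\end{equation}

Now assume that $\omega(t')=0$. Let $t''>t'$ and $\delta=\int_{t'}^{t''}\int_{-X}^X|Dc|^2$. We can split $[t',t'']$ into at most $1+n\delta/\eta^2$ intervals satisfying \eqref{eqn:slab}. Iterating \eqref{eqn:step},
$$\omega(t'')\le CX^{1/2}E_X\,C_0^{1+n\delta/\eta^2}\,2^{-\sigma n}\qquad\forall n\ge n_0 .$$
If $\delta\log C_0<\sigma\eta^2\log2$, we let $n\to\infty$ and obtain $\omega(t'')=0$. Since $\omega(0)=0$, finitely many such steps show that $\omega=0$ on $[0,T]$. As $X$ is arbitrary, $\partial_xu=0$ and $\partial_tu=\partial_xv=0$. Hence $u=0$.
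\end{proof}

\section{Uniqueness in higher dimension}\label{sec:nd}

Here we work with the energy at the level of $L^2\times H^{-1}$, and we close the estimate by the method of Yudovich \cite{Y}. We need the following theorem of Meyers \cite{M}. There are $q>2$ and $C$, depending only on $d$ and $\Lambda$, such that if $A=A(x)$ satisfies \eqref{eqn:ell}, $f\in L^2(\R^d)$, and $w\in H^1(\R^d)$ solves $w-\nabla\cdot(A\nabla w)=f$, then
\begin{equation}\label{eqn:meyers}
\|\nabla w\|_{L^q(\R^d)}\le C\|f\|_{L^2(\R^d)} .
\end{equation}
(This global form follows by summing the interior estimate over unit balls.)

\begin{proof}[Proof of Theorem~\ref{thm:nd}(i)]
Let $u$ be a finite energy solution with zero data; constants may depend on $u$. For a large integer $n_0$ define
$$m(t)=\sup_{n\in\mathbb N,\ n\ge n_0}\frac{\|\partial_tA(t,\cdot)\|_{L^n}}{\theta(n)} .$$
By Chebyshev's inequality $|\{m>\lambda\}|\le\sum_{n\ge n_0}\lambda^{-n}$ for $\lambda>1$, so $m\in L^1(0,T)$. Also, $t\mapsto A(t)-A(0)$ is absolutely continuous with values in $L^n$ for $n\ge n_0$.

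The function $f=\partial_tu$ is bounded in $L^2$ and Lipschitz in $H^{-1}$. Let $w(t)\in H^1$ solve $w-\nabla\cdot(A(t)\nabla w)=f(t)$, and set
$$\cE(t)=\|u(t)\|_{L^2}^2+\langle f(t),w(t)\rangle\ge\|u(t)\|_{L^2}^2+\|w(t)\|_{L^2}^2+\Lambda^{-2}\|\nabla w(t)\|_{L^2}^2 .$$
By \eqref{eqn:meyers}, $\nabla w$ is bounded in $L^2\cap L^q$. Subtracting the equations at two times, we get
$$\|w(t')-w(t)\|_{H^1}\le C\|f(t')-f(t)\|_{H^{-1}}+C\|A(t')-A(t)\|_{L^{n_0}} .$$
So $w$ is continuous in $H^1$, and $\nabla w$ is continuous in $L^p$ for $2\le p<q$. By the symmetry of $A$,
\begin{equation*}
\begin{split}
\langle f(t'),w(t')\rangle-\langle f(t),w(t)\rangle={}&\langle f(t')-f(t),w(t')+w(t)\rangle\\
&-\int_{\R^d}\big(A(t')-A(t)\big)\nabla w(t)\cdot\nabla w(t')\,dx .
\end{split}
\end{equation*}
Hence $\cE$ is absolutely continuous. We have $\langle f',w\rangle=-\int A\nabla u\cdot\nabla w$ and $\int uf=\int(uw+A\nabla u\cdot\nabla w)$. Therefore, for a.e.\ $t$,
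$$\cE'=2\int_{\R^d}uw\,dx-\int_{\R^d}\partial_tA\,\nabla w\cdot\nabla w\,dx .$$
Let $\alpha=q/(q-2)$. By H\"older's inequality and interpolation between $L^2$ and $L^q$, for all integers $n\ge n_0$,
$$\cE'\le\cE+m\,\theta(n)\,\|\nabla w\|_{L^2}^{2(1-\alpha/n)}\|\nabla w\|_{L^q}^{2\alpha/n}\le\cE+Cm\,\theta(n)\,\cE^{1-\alpha/n},$$
with $C$ independent of $n$. Where $0<\cE\le e^{-n_0}$, we put $y=\log(1/\cE)$ and choose $n=\lceil y\rceil$. This gives
$$-y'\le C(1+m)\,\theta(y+1).$$
If $\cE$ were not identically zero, then, since $\cE(0)=0$, there would be an interval $(t',t'')$ on which $0<\cE\le e^{-n_0}$, with $\cE(t')=0<\cE(t'')$. Integrating over it, we would get $\int^\infty dy/\theta(y+1)\le C\int_0^T(1+m)\,dt<\infty$, a contradiction.
\end{proof}

\section{Nonuniqueness}\label{sec:non}

As in \cite{P,CJS}, we first build the solution and then read off the coefficient from the equation. The solution is a sum of waves that travel alternately to the left and to the right, and each wave is generated by the previous one. The derivative of each wave has tall positive spikes and a shallow negative part. We change the coefficient only on the spikes of the previous wave, where the quantity by which we divide stays positive. We write $\Box=\partial_t^2-\Delta$.

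\begin{proof}[Proof of Theorem~\ref{thm:1d}(ii)]
Fix $M>2^{l}$. Let $f$ and $\zeta\ge0$ be smooth $1$-periodic functions such that $\zeta\not\equiv0$, $f''\ge-1/4$, and $f''=M$ on $\supp\zeta$. Let $\chi\in C_c^\infty(1,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[4/3,5/3]$. Let $\psi\in C_c^\infty(4/3,5/3)$ be nonnegative and not identically zero. For $n$ large we set
$$F(y)=n^{-2}\chi(y)f(ny),\qquad G(y)=\frac{\int_{-\infty}^y\psi(z)\zeta(nz)\,dz}{\int_\R\psi(z)\zeta(nz)\,dz}.$$
Then $0\le G\le1$, $F''=M$ on $\supp G'$, and, with $C$ independent of $n$,
$$F''\ge-\frac14-\frac Cn,\qquad|F'G'|+|FG''|\le\frac Cn .$$
Let $X_j=t+(-1)^jx$, and define
$$\Phi=\sum_{j\ge0}\Phi_j,\qquad\Phi_j=(4M)^{-j}F(2^jX_j)\,G(2^{j+1}X_{j+1}).$$
The series converges in $C^{l+1}(\R^2)$, and $\Phi$ is supported in $\{|x|\le t\}$. Omitting the arguments of $F$ and $G$, we have
$$\Box\Phi_j=8M^{-j}F'G',\qquad\partial_x^2\Phi_j=M^{-j}(F''G-4F'G'+4FG'').$$
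In particular $\Box\Phi_j$ is supported in the compact set
$$K_j=\{2^jX_j\in\supp\chi,\ 2^{j+1}X_{j+1}\in\supp G'\}.$$
These sets are disjoint, and $|t|+|x|$ is comparable to $2^{-j}$ on $K_j$. Near $K_j$ only $\Phi_j$ and $\Phi_{j+1}$ are nonzero, and $G(2^{j+2}X_j)=1$. Thus $\partial_x^2\Phi_{j+1}=M^{-j}$ on $K_j$, and for $n$ large
$$\partial_x^2\Phi\ge M^{-j}\Big(1-\frac14-\frac Cn\Big)\ge\frac12M^{-j}\qquad\mbox{on }K_j .$$
Define $a=1+\Box\Phi/\partial_x^2\Phi$ on $\bigcup_jK_j$, and $a=1$ elsewhere. Then $a$ is smooth outside the origin, and $|a-1|\le C/n\le\eps$ for $n$ large. Near $K_j$, the function $a$ is a fixed smooth function of $(2^jX_j,2^{j+1}X_{j+1})$, which gives the bound on $Da$. Finally $\partial_t^2\Phi=a\,\partial_x^2\Phi$, so $u=\partial_x\Phi$ solves the equation, and $\partial_xu>0$ on every $K_j$.
\end{proof}

In this example $Da$ has size $L^{-1}$ on a set of diameter $L=2^{-j}$. When $d\ge2$, waves of very high frequency can be confined to a layer whose thickness $w$ is much smaller than $L$, and this reduces all the finite $L^p$ norms of $Da$. The next lemma selects the lengths and the thicknesses.

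\begin{lemma}\label{lemma:param}
Let $\theta$ be as in Theorem~\ref{thm:nd}(ii). There are positive sequences $w_j,L_j$ such that
$$\frac{w_{j+1}}{w_j}\to1,\qquad\frac{L_{j+1}}{L_j}\to1,\qquad\frac{w_j}{L_j}\to0,\qquad\sum_jL_j<\infty,$$
and $w_j^{1/p}\le\theta(p)L_j$ for all $j$ and all $p\ge1$.
\end{lemma}
\begin{proof}
For $y\ge0$ let $\ell(y)=\sum_{i\ge0}\exp(-2^{-i-1}y)/\theta(2^i)$. This function is decreasing, and $\int_0^\infty\ell=\sum_i2^{i+1}/\theta(2^i)<\infty$. It satisfies $\ell(y+\delta)\ge e^{-\delta/2}\ell(y)$ for $\delta\ge0$. If $2^i\le p\le2^{i+1}$, then
$$e^{-y/p}\le\exp(-2^{-i-1}y)\le\theta(2^i)\ell(y)\le\theta(p)\ell(y).$$
Choose positive integers $N_n\to\infty$ with $\sum_nN_n\ell(n)<\infty$. Let $y_j$ be the increasing enumeration of the numbers $n+i/N_n$, where $n\ge0$ and $0\le i<N_n$. Then $y_j\to\infty$ and $y_{j+1}-y_j\to0$, and we can take $w_j=e^{-y_j}$, $L_j=\ell(y_j)$.
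\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nd}(ii)]
We use the sequences of Lemma~\ref{lemma:param} for $j\ge j_0$, with $j_0$ large. Constants do not depend on $j$, $j_0$ or $\theta$, and $o(1)$ refers to $j\to\infty$. It is enough to obtain $\|Da\|_{L^p}\le C\theta(p)$, because $\theta$ can be replaced by $\theta/C$. We write $x=(x_1,x_2,x'')$; if $d=2$, everything that involves $x''$ is omitted.

{\it Step 1: a broken light ray.} Let
$$\eps_j=(-1)^{\lfloor j/2\rfloor}\frac{w_j}{L_j},\qquad\mu_j=(-1)^j\sqrt{1-\eps_j^2},\qquad e_j=(\mu_j,\eps_j,0,\dots,0).$$
Set $\nu_j=(1,e_j)$, $T_j=\partial_t+e_j\cdot\nabla$ and $g_j=1-e_j\cdot e_{j+1}=2+o(1)$. Define the points $P_j=20\sum_{i>j}L_i\nu_i$, and let $t_j$ be the time coordinate of $P_j$. We introduce two affine functions that vanish at $P_j$:
$$\phi_j=t-e_j\cdot x+{\rm const},\qquad s_j=x_2-\alpha_jt-\beta_jx_1+{\rm const}.$$
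Here $\alpha_j,\beta_j$ are determined by $T_js_j=T_{j+1}s_j=0$, so they are $O(|\eps_j|)$. Note that $T_j\phi_j=0$. Since $P_j-P_{j+1}$ is parallel to $\nu_{j+1}$, the functions $\phi_{j+1}$ and $s_{j+1}$ vanish at $P_j$ too. Moreover
$$\lambda_j:=T_js_{j+1}=(T_j-T_{j+2})s_{j+1}=\eps_j-\eps_{j+2}+O(|\eps_j|^3)=(2+o(1))\eps_j .$$
Hence $\tau_j=s_{j+1}/\lambda_j$ satisfies $T_j\tau_j=1$. Put $\rho_j=\sum_{i=j_0}^jw_i$, and
$$S_j=\big\{|\phi_j|\le6L_j,\ \ |s_j|\le2w_j,\ \ |\tau_j|\le L_j/10,\ \ |x''|\le\rho_{j+1}\big\}.$$

Write a point as $P_j+\xi\nu_j+\xi'\nu_{j+1}+(0,0,\xi'',x'')$. In these coordinates
$$s_j=\xi'',\qquad\tau_j=\xi+\xi''/\lambda_j,\qquad\phi_j=g_j\xi'-\eps_j\xi'',\qquad\phi_{j+1}=g_j\xi-\eps_{j+1}\xi''.$$
On $S_j$ we thus have $|\xi|\le(1.1+o(1))L_j$ and $|\xi'|\le(3+o(1))L_j$. It follows that $|S_j|\le w_jL_j$, and that on $S_j$
\begin{equation}\label{eqn:Sj}
t\in I_j:=[t_j-5L_j,t_j+5L_j],\qquad|\phi_{j+1}|\le3L_{j+1},\qquad|s_{j+1}|\le w_{j+1}.
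\end{equation}
The intervals $I_j$ are disjoint, lie in $(0,1/2)$ and decrease to $0$. The sets $S_j$ lie in $\{|x|\le1\}$. We also have
\begin{equation}\label{eqn:tau}
\tau_{j+1}\ge L_{j+1}/10\qquad\mbox{on }S_j .
\end{equation}
Otherwise, by \eqref{eqn:Sj}, a ray with direction $\nu_{j+1}$ issued from a point of $S_j$ would meet $S_{j+1}$ at the same or a later time. This is impossible, since $I_{j+1}$ precedes $I_j$.

Fix smooth functions $\chi,\Theta:\R\to[0,1]$ such that $\chi=1$ on $[-1,1]$, $\supp\chi\subseteq[-2,2]$, $\Theta=0$ on $(-\infty,-1]$ and $\Theta=1$ on $[1,\infty)$. Let $0\le\psi_j(x'')\le1$ be a cutoff that equals $1$ for $|x''|\le\rho_j$ and $0$ for $|x''|\ge\rho_{j+1}$, with derivatives of order $n$ bounded by $C_nw_j^{-n}$. The envelope of the $j$-th wave is
$$B_j=\chi\Big(\frac{\phi_j}{3L_j}\Big)\chi\Big(\frac{s_j}{w_j}\Big)\psi_j(x'')\,\Theta\Big(\frac{10\tau_j}{L_j}\Big).$$
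It is supported in $S_j+[0,\infty)\nu_j$, and $T_j$ acts only on its last factor. By \eqref{eqn:Sj} and \eqref{eqn:tau},
\begin{equation}\label{eqn:B}
\supp T_jB_j\subseteq S_j\subseteq\{B_{j+1}=1\},\qquad|D^nB_j|+L_j|D^nT_jB_j|\le C_nw_j^{-n}.
\end{equation}

{\it Step 2: the waves.} Let $m_j=2^{-j}$, $k_j=w_j^{-d-4}$ and $\vartheta_j=k_j\phi_j$. Fix smooth $2\pi$-periodic functions $F$, with mean $0$, and $\zeta$, with mean $1$, such that $F'\ge-1$ everywhere and $F'=10$ on $\supp\zeta$. Define
$$z_j=H_jF(\vartheta_j)\zeta(\vartheta_{j+1}),\qquad H_j=\frac{2m_j}{\mu_j^2k_j}T_jB_j .$$
Let $u_j$ be the solution of $\Box u_j=\partial_1z_j$ that vanishes before the time interval $I_j$. We claim that for $t\le1$ and $n\ge0$
\begin{equation}\label{eqn:wkb}
|\partial_1u_j-m_jB_jF'(\vartheta_j)|\le Cm_jw_j,\qquad|D^{n+1}u_j|\le C_nm_jk_j^n .
\end{equation}

To keep track of the errors, we write $f=O_j(\delta)$ if $f(t,x)=G(t,x,\vartheta_j,\vartheta_{j+1})$, where $G$ has the following properties for $t\le1$. It is smooth and $2\pi$-periodic in its last two variables. It vanishes before $I_j$ and for $|x|\ge2$. Its derivatives of order $n$ in $(t,x)$ and $n'$ in the last two variables are bounded by $C_{n,n'}\delta w_j^{-n}$. If $f=O_j(\delta)$, then $D^nf=O_j(\delta k_j^n)$. Moreover, the solution $W$ of $\Box W=f$ that vanishes before $I_j$ satisfies
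\begin{equation}\label{eqn:wiener}
|D^{n+1}W|\le C_n\delta\,w_j^{-d-1}k_j^n\qquad\mbox{for }t\le1 .
\end{equation}
It suffices to check this for $n=0$. Duhamel's formula bounds $|DW|$ by $C\int_0^1\|\hat f(t,\cdot)\|_{L^1}\,dt$, where $\hat f$ is the Fourier transform in $x$. Expand $G$ in a Fourier series in its last two variables. The coefficients are compactly supported in $x$, and their $C^{d+1}$ norms add up to at most $C\delta w_j^{-d-1}$. Multiplication by a plane wave only translates the Fourier transform. Thus $\|\hat f(t,\cdot)\|_{L^1}\le C\delta w_j^{-d-1}$, which proves \eqref{eqn:wiener}.

Let $\tilde F$ and $Z$ be periodic primitives of $F$ and $\zeta-1$, and set
\begin{align*}
U_j&=-\frac{m_j}{\mu_jk_j}B_jF(\vartheta_j),\\
V_j&=-\frac{H_j}{2g_jk_jk_{j+1}}\Big(\mu_jk_jF(\vartheta_j)Z(\vartheta_{j+1})+\mu_{j+1}k_{j+1}\tilde F(\vartheta_j)\zeta(\vartheta_{j+1})\Big).
\end{align*}
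By \eqref{eqn:B}, $H_j=O_j(m_j/(k_jL_j))$ and $V_j=O_j(m_j/(k_j^2L_j))$. The phases are characteristic, so
\begin{align*}
\Box\big(B_jF(\vartheta_j)\big)&=2k_jF'(\vartheta_j)T_jB_j+F(\vartheta_j)\Box B_j,\\
\Box\big(f_1(\vartheta_j)f_2(\vartheta_{j+1})\big)&=2g_jk_jk_{j+1}f_1'(\vartheta_j)f_2'(\vartheta_{j+1}).
\end{align*}
Up to errors $O_j(m_j/(k_jw_j^2))$, we therefore have
\begin{align*}
\partial_1z_j&\simeq-\mu_jk_jH_jF'(\vartheta_j)\zeta(\vartheta_{j+1})-\mu_{j+1}k_{j+1}H_jF(\vartheta_j)\zeta'(\vartheta_{j+1}),\\
\Box U_j&\simeq-\mu_jk_jH_jF'(\vartheta_j),\\
\Box V_j&\simeq-\mu_jk_jH_jF'(\vartheta_j)\big(\zeta(\vartheta_{j+1})-1\big)-\mu_{j+1}k_{j+1}H_jF(\vartheta_j)\zeta'(\vartheta_{j+1}).
\end{align*}
Hence $W_j=u_j-U_j-V_j$ satisfies $\Box W_j=O_j(m_j/(k_jw_j^2))$. By \eqref{eqn:wiener} and the choice of $k_j$, we get $|D^{n+1}W_j|\le C_nm_jw_jk_j^n$. The same bound holds for $V_j$, and $\partial_1U_j=m_jB_jF'(\vartheta_j)+O_j(m_j/(k_jw_j))$. This proves \eqref{eqn:wkb}.

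{\it Step 3: the coefficient.} Since $k_{j+1}/k_j\to1$, by \eqref{eqn:wkb} the series $u=\sum_ju_j$ converges with all its derivatives for $t\le1$. For $t\ge1/2$ the sum is a free wave, so $u\in C^\infty(\R^{1+d})$. It is supported in $\{t\ge0,\ |x|\le t+1\}$, and $\Box u=\partial_1\sum_jz_j$.

The function $z_j$ is supported in the compact set $K_j=S_j\cap\{\vartheta_{j+1}\in\supp\zeta\}$. This set is not empty, since $k_jL_j\to\infty$. For $t\in I_j$ the waves $u_i$ with $i<j$ vanish. On $K_j$ we have $B_{j+1}F'(\vartheta_{j+1})=10$, while $B_iF'(\vartheta_i)\ge-1$ everywhere. By \eqref{eqn:wkb},
\begin{equation}\label{eqn:lower}
\partial_1u\ge10m_{j+1}-\sum_{i\ge j}m_i(1+Cw_i)\ge m_j,\qquad|D^2u|\le C\sum_{i\ge j}m_ik_i\le Cm_jk_j\qquad\mbox{on }K_j .
\end{equation}
We define $a=1+z_j/\partial_1u$ on $K_j$, and $a=1$ outside these sets. Then $a$ is smooth for $t\ne0$, and $(a-1)\partial_1u=\sum_jz_j$, so \eqref{eqn:diag} holds. By \eqref{eqn:lower}, the points of $K_j$ belong to $\supp u$, and so does their limit $(0,0,0,x'')$ for $|x''|\le\rho_{j_0}$; in particular $0\in\supp u$.

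Finally, $|z_j|\le Cm_j/(k_jL_j)$ and $|Dz_j|\le Cm_j/L_j$. By \eqref{eqn:lower},
$$|a-1|\le\frac{C}{k_jL_j}\le\frac12,\qquad|Da|\le\frac{C}{L_j}\qquad\mbox{on }K_j .$$
Using $|S_j|\le w_jL_j$ and Lemma~\ref{lemma:param}, we obtain for every $p\ge1$
$$\sum_j\int_{K_j}|Da|^p\,dx\,dt\le\sum_j\Big(\frac{Cw_j^{1/p}}{L_j}\Big)^pL_j\le\big(C\theta(p)\big)^p .$$
So $a-1$ is the sum of a series of smooth functions with disjoint supports that converges in $W^{1,p}(\R^{1+d})$, and $\|Da\|_{L^p}\le C\theta(p)$.
\end{proof}

\end{document}
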